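# The Approximation Threshold of Fully Dynamic Submodular Maximization over Matroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the best approximation ratio that can be maintained with few oracle queries for monotone submodular maximization under a matroid constraint, when elements are inserted and deleted. It was known to lie between 1/4 and 1/2. We show that it is ρ = 0.31784…. Our algorithm makes polylogarithmically many value queries in every update and works against an adaptive adversary. It adapts the passive levels and background rebuilding that Solomon, Uzrad and Zhang developed for dynamic set cover. Any ratio above ρ requires polynomially many queries per update, even amortized. The lower bound also shows that ρ is optimal for single-pass streaming algorithms that make polynomially many queries.

## 1. Introduction

A monotone submodular function $f$ with $f(\emptyset)=0$ and a matroid of rank $k$ are fixed in advance. A set $V_t$ of *live* elements starts empty and undergoes $n$ insertions and deletions; $n$ and $k$ are known. After update $t$ the algorithm outputs an independent set $S_t\subseteq V_t$. We write $\mathrm{OPT}_t$ for the best value of such a set.

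The algorithm may query sets of elements inserted so far, including deleted ones. As in previous work, its cost is the number of oracle queries. An *oblivious* adversary fixes the updates in advance. An *adaptive* adversary sees the algorithm's whole state, including its past coin flips.

### Previous results

- **Cardinality constraint.** The ratio $1/2-\varepsilon$ is achievable [13, 15], with polylogarithmic expected amortized cost [13, 2].
- **Matroid constraint.** The best known ratio is $1/4-\varepsilon$. Its expected cost was reduced from $\tilde O(k^2)$ [9] to $\tilde O(k)$ [3], and recently to polylogarithmic amortized [4].
- **Hardness.** Chen and Peng [8] showed that the ratio $1/2+\varepsilon$ requires $n^{\tilde\Omega(\varepsilon)}/k^3$ amortized queries. No stronger bound was known for matroids.

All these algorithms assume an oblivious adversary.

Let $\alpha=1.14619\ldots$ be the positive root of $e^\alpha=\alpha+2$, and let
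$$\rho=\frac1{\alpha+2}=\frac{1-e^{-\alpha}}{1+\alpha}=0.31784\ldots$$
In the single-pass *streaming* model, Feldman, Liu, Norouzi-Fard, Svensson and Zenklusen [10] achieve $\rho-\varepsilon$ for matroids. The constant appeared earlier in [6]. A recent preprint [18] rules out streaming ratios above $0.31857$ with $k\,\mathrm{polylog}(n)$ bits of memory. Memory bounds do not apply to dynamic algorithms, which may store everything.

### New results

**Theorem 1.** Let $\varepsilon>0$ and $n\ge\max\{k,1/\varepsilon\}$. There is a fully dynamic algorithm that makes $O(\varepsilon^{-6}\log^4 n)$ value queries and $\mathrm{poly}(k,\log n,1/\varepsilon)$ independence queries in every update. Against an adaptive adversary, with probability at least $1-1/n$, it has $f(S_t)\ge(\rho-\varepsilon)\mathrm{OPT}_t$ for all $t$. For a cardinality constraint the ratio is $1/2-\varepsilon$.

**Theorem 2.** For every $\varepsilon>0$ there is $c>0$ such that, for infinitely many $n$, no randomized algorithm making $n^{1+c}$ value queries in expectation over $n$ updates guarantees $\mathbb E f(S_t)\ge(\rho+\varepsilon)\mathrm{OPT}_t$ for all $t$. This holds for a fixed update sequence and a known partition matroid of rank $(\log n)^{O_\varepsilon(1)}$.

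**Theorem 3.** For every $\varepsilon>0$ there is $c>0$ such that no single-pass algorithm on $n$ elements achieves expected ratio $\rho+\varepsilon$ if it stores at most $n^c$ elements, queries and outputs only stored elements, and makes polynomially many queries. This holds for partition matroids of rank $(\log n)^{O_\varepsilon(1)}$.

Thus $\rho$ is the exact threshold for dynamic algorithms with $\mathrm{poly}(k,\log n)$ queries per update. To our knowledge, Theorem 1 is also the first polylogarithmic bound that holds in the worst case, or against an adaptive adversary, even for a cardinality constraint.

**Scope.** Our running time per update is polynomial, not polylogarithmic. For a matroid given by an oracle, the final rounding uses $\mathrm{poly}(k)$ independence queries, so [4] remains cheaper in that measure. Theorem 3 reaches the exact constant and allows more memory than [18], but it restricts the queries, so it does not subsume that result.

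### Ideas and credit

Solomon, Uzrad and Zhang [16], building on [5], deamortize greedy set cover by never repairing an invariant locally. An element may be *passive* at some levels and clean at others. Deleted elements stay in the structure as *dead*. Each level tolerates a small fraction of such defects, so all levels can be rebuilt at once in the background. Overlapping windows remove the dependence on the range of weights.

We follow this plan. The obstacle is that one deletion can destroy most of the value, so counting defects is not enough. We therefore accept elements fractionally and give each level a *quota* on the value one element may contribute. An element that reaches the quota is passive at that level. The quota bounds both the number of passive elements and the damage from deletions.

Our acceptance rules are interruptible versions of those in [1, 10]. A trimmed-mean estimator lets them run with polylogarithmically many queries.

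The lower bound uses the tree-shaped update sequence of [8], hides optimal elements among decoys as in [11, 12], and smooths the function in the spirit of [17]. Its main ingredient is a stopping rule for a random walk that satisfies an exact identity on every path (Lemma 4).

## 2. The algorithm

We take $\varepsilon$ small, prove the ratios up to $O(\varepsilon)$, and rescale. Loops of the matroid are discarded on arrival. Write $f(e\mid S)=f(S\cup\{e\})-f(S)$.

### 2.1 Histories and estimates

A *history* is a sequence of *entries*. Entry $j$ has an element $e_j$, a weight $w_j\ge0$ and a mass $x_j\in[0,1]$. An element may have several entries. The *value* of the history is $Z=\sum_jx_jw_j$.

For a vector $y$ of masses, let $R(y)$ include $e_j$ with probability $y_j$, independently over entries. Let $R_{<j}(y)$ use only the entries before $j$. Put $X_j=f(e_j\mid R_{<j}(x))$, and let $Q_j$ be the quantile function of $X_j$.

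Let $\eta=\varepsilon^2$. When entry $j$ is created, draw $O(\eta^{-2}\log n)$ fresh samples of $X_j$. Let $\hat Q$ be their empirical quantile function, and set $w_j=\int_0^{1-\eta}\hat Q$.

By the Dvoretzky–Kiefer–Wolfowitz inequality [14], the empirical distribution function of $s$ samples is uniformly within $\eta$ of the true one, except with probability $2e^{-2s\eta^2}$. In that case $Q_j(p-\eta)\le\hat Q(p)\le Q_j(p+\eta)$ wherever these are defined, so
$$\int_0^{1-2\eta}Q_j\ \le\ w_j\ \le\ \mathbb E X_j. \tag{1}$$
The element and the preceding history are fixed before the samples are drawn. Hence, even against an adaptive adversary, all of the polynomially many estimates satisfy (1) with probability at least $1-1/(2n)$. We assume that they do.

**Lemma 1.**

(a) If $0\le y\le x$, then $\mathbb E f(R(y))\ge\sum_jy_jw_j$.

(b) Let every element of a set $O$ have an entry. For $o\in O$, let $w(o)$ be the weight of any one of its entries, or $0$ if it has an entry of mass $1$. Then
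$$f(O)\le(1+O(\varepsilon))\Big(Z+\sum_{o\in O}w(o)\Big).$$

*Proof.* Telescoping gives
$$\mathbb E f(R(y))=\sum_jy_j\,\mathbb E f(e_j\mid R_{<j}(y)). \tag{2}$$
Part (a) follows from submodularity and (1).

For (b), write $R=R(x)$ and let $x'_j=1-\sqrt{1-x_j}\in[x_j/2,x_j]$. The set $R_{<j}(x)$ is distributed as the union of two independent copies of $R_{<j}(x')$. So $X_j$ is at most the minimum of two independent variables with mean $\nu_j=\mathbb E f(e_j\mid R_{<j}(x'))$. Therefore $\mathbb E X_j^2\le\nu_j^2$. By (1) and Cauchy–Schwarz,
$$\mathbb E X_j-w_j\le\int_{1-2\eta}^1Q_j\le\sqrt{2\eta}\,\nu_j .$$
By (2), $\sum_jx_j\nu_j\le2\,\mathbb E f(R(x'))\le2\,\mathbb E f(R)$. Hence $\mathbb E f(R)\le Z+2\sqrt{2\eta}\,\mathbb E f(R)$, which gives $\mathbb E f(R)\le(1+O(\varepsilon))Z$.

For $o\in O$ with chosen entry $j$, let $\mathcal E_o$ be the event of probability $1-2\eta$ on which $X_j$ takes its lowest values, with ties broken at random. If $o$ has an entry of mass $1$, let $\mathcal E_o$ be the sure event. Let $O'$ consist of the elements whose events occur.

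We have $f(O')\le f(R)+\sum_{o\in O'}f(o\mid R)$, so (1) gives $\mathbb E f(O')\le\mathbb E f(R)+\sum_ow(o)$. Now fix an order on $O$. Submodularity gives $f(O')\ge\sum_{o\in O'}f(o\mid O_{<o})$, so $\mathbb E f(O')\ge(1-2\eta)f(O)$. ∎

### 2.2 Filling rules

Fix a target $\Gamma>0$, and assume all elements have $f(\{e\})\le10\Gamma$. A *filling rule* raises the mass of the newest entry $j$ continuously from $0$. It may be interrupted at any moment. If it runs to completion, the entry is *settled*.

**Cardinality rule.** If $w_j\ge\Gamma/k$, raise $x_j$ to $1$. Otherwise leave it at $0$. For this rule put $(\lambda,\mu)=(1,1)$.

**Matroid rule.** Let $m=\lceil1/\varepsilon\rceil$ and $\tau_c=(\varepsilon\Gamma/k)e^{\alpha c/m}$ for integers $c\ge0$. For each $c$ and each $u\in[0,1)$, keep a set $I_{c,u}$ of entries whose elements are distinct and independent. These sets start empty.

For each $c$ with $\tau_c\le w_j$, sweep $u$ upward through the values at which $I_{c,u}$ does not span $e_j$. Add $j$ to each such $I_{c,u}$, and raise $x_j$ at rate $\tau_c/(mw_j)$ per unit of $u$. For this rule put $(\lambda,\mu)=(\alpha,1-e^{-\alpha})$.

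The mass stays at most $1/(m(1-e^{-\alpha/m}))\le1/\alpha+1/m<1$. By construction,
$$Z=\frac1m\sum_c\tau_c\int_0^1|I_{c,u}|\,du. \tag{3}$$

The span of $I_{c,u}$ is nonincreasing in $u$. A sweep preserves this property, because the sets before its starting point already span $e_j$. Each entry creates at most one new breakpoint in $u$. So binary search finds the start of a sweep with $O(\log n)$ independence queries.

**Lemma 2.** Suppose $Z\le\Gamma$.

(a) If $O$ is independent and each of its elements has a settled entry, then, using these entries, $\sum_{o\in O}w(o)\le(\lambda+O(\varepsilon))\Gamma$.

(b) There is a vector $0\le y\le x$ with $\sum_jy_jw_j\ge\mu Z$, and a random independent set $J$ with $\Pr[e\in J]\ge\min\{1,\sum_{j:e_j=e}y_j\}$ for every $e$. Sampling $J$ takes $O(k\log(k/\varepsilon))$ independence queries and no value queries.

*Proof.* For the cardinality rule, each $w(o)$ is below $\Gamma/k$, which proves (a). The total mass is at most $Zk/\Gamma\le k$. So (b) holds with $y=x$, by systematic sampling.

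For the matroid rule, every $I_{c,u}$ spans $\{o\in O:w(o)\ge\tau_c\}$. This set therefore has size at most $|I_{c,u}|$. Also
$$w(o)\le\tau_0+\sum_{c:\tau_c\le w(o)}(\tau_{c+1}-\tau_c).$$
Summing over $o$ and using (3) gives $\sum_ow(o)\le\varepsilon\Gamma+m(e^{\alpha/m}-1)Z$. This proves (a).

For (b), choose $u\in[0,1)$ and a residue $s$ modulo $m$ uniformly. Build $J$ greedily from the sets $I_{c,u}$ with $c\equiv s$, in decreasing order of $c$. An entry picked from $I_{c,u}$ receives credit $\tau_c$.

After class $c$, at least $|I_{c,u}|$ entries have been picked. Moreover $\tau_c\ge\mu\sum_{c'\le c,\,c'\equiv s}\tau_{c'}$. So the total credit is at least $\mu\sum_{c\equiv s}\tau_c|I_{c,u}|$, whose mean is $\mu Z$.

Let $y_jw_j$ be the expected credit of entry $j$, with $y_j=0$ if $w_j=0$. Then $y_j\le x_j$ by the rate at which $x_j$ was raised. Credits are at most $w_j$, so $y_j\le\Pr[j\text{ is picked}]$. At most one entry of each element is picked, and (b) follows. ∎

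### 2.3 Passive elements and background rebuilding

Let $L=\lceil\log_2n\rceil+1$ and $\Lambda=\lceil4L/\varepsilon\rceil$. The quotas are $q_0=\infty$ and $q_i=\Gamma/(\Lambda2^i)$ for $i\ge1$.

For each level $0\le i\le L$ and each time $t$ divisible by $2^i$, we define a *state* $\Sigma(i,t)$. It consists of a history, the data of the filling rule, and a set of *passive* elements. It is *full* if $Z=\Gamma$. A finished state is never modified. The states $\Sigma(i,0)$ are empty, and level $L$ has no other state.

For $t>0$, the *parent* of $\Sigma(i,t)$ is $\Sigma(i+1,t')$, where
$$t'=\max\{0,\ 2^{i+1}(\lfloor t/2^{i+1}\rfloor-1)\}.$$
Thus $t-t'<2^{i+2}$, and either $t'=0$ or $t'+2^{i+1}\le t$.

To build $\Sigma(i,t)$, start from the parent's history and filling data, with no passive elements. Go through the elements of $V_t$ that are passive in the parent or were inserted during $(t',t]$. For each one:

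1. Append an entry $j$ and estimate its weight.
2. Run the filling rule.
3. If $x_jw_j$ reaches $q_i$, interrupt the rule and declare the element passive.

The whole job stops as soon as $Z=\Gamma$, and stops at once if the parent is full.

For $i\ge1$, the elements of this job are spread evenly over updates $t+1,\dots,t+2^i$. The level-$0$ job runs at the end of update $t$. So every parent is finished when it is needed.

**Lemma 3.**

(a) Each update creates $O(L\Lambda)$ entries.

(b) Call an entry of $\Sigma(0,t)$ *dead* if its element is not in $V_t$. The dead entries have total value at most $\varepsilon\Gamma$.

(c) If $\Sigma(0,t)$ is not full, every element of $V_t$ has a settled entry in it.

*Proof.* (a) A passive element of a level-$(i+1)$ state contributes $q_{i+1}$ to $Z\le\Gamma$. So there are at most $\Lambda2^{i+1}$ of them. A level-$i$ job therefore handles at most $\Lambda2^{i+1}+2^{i+2}$ elements in $2^i$ updates.

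(b) Let $\Sigma(i,t_i)$ be the level-$i$ ancestor of $\Sigma(0,t)$. Then $t-t_i\le\sum_{l<i}2^{l+2}<2^{i+2}$. The entries it appended belong to distinct elements of $V_{t_i}$, so fewer than $2^{i+2}$ of them are dead. No level-$0$ entry is dead. The total is at most $\sum_{i=1}^{L}2^{i+2}q_i\le\varepsilon\Gamma$.

(c) By induction from parent to child, in a state $\Sigma(i,t)$ that is not full, each element of $V_t$ is passive or has a settled entry. Level $0$ has no passive elements. ∎

### 2.4 Proof of Theorem 1

For each power $\Gamma$ of $1+\varepsilon$, run a copy of the structure on the elements with $\varepsilon\Gamma/k\le f(\{e\})\le10\Gamma$. Each copy has its own clock, which advances only when one of its elements is updated. An update affects $O(\varepsilon^{-1}\log n)$ copies. In each it creates $O(\varepsilon^{-1}\log^2n)$ entries, and each entry costs $O(\varepsilon^{-4}\log n)$ value queries. This gives the stated bound.

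Suppose a copy has $\mathrm{OPT}_t\le10\Gamma$ and is not full. It excludes only light elements of the optimum, of total value at most $\varepsilon\Gamma$. Lemmas 1(b), 2(a) and 3(c) then give $\mathrm{OPT}_t\le(1+\lambda+O(\varepsilon))\Gamma$. Consequently, if $\mathrm{OPT}_t>0$, the largest full copy has
$$\Gamma\ge(1-O(\varepsilon))\,\mathrm{OPT}_t/(1+\lambda).$$
If no copy is full, output $\emptyset$.

Apply Lemma 2(b) to the largest full copy, and set $y_j=0$ on dead entries. Let $p_e=\Pr[e\in J\cap V_t]$, and let $F$ be the multilinear extension of $f$. By monotonicity and Lemmas 1(a) and 3(b),
$$F(p)\ge(\mu-\varepsilon)\Gamma\ge\Big(\frac{\mu}{1+\lambda}-O(\varepsilon)\Big)\mathrm{OPT}_t .$$
The ratio $\mu/(1+\lambda)$ is $\rho$ for the matroid rule and $1/2$ for the cardinality rule.

To round, draw $r=\lceil k^2/\varepsilon\rceil$ fresh copies of $J\cap V_t$, and let $\hat p$ be their average indicator vector. Pass from $p$ to $\hat p$ one sample at a time. Each step has mean zero and $\ell_1$-norm at most $2k/r$. The second partial derivatives of $F$ on live elements are at most $\mathrm{OPT}_t$ in absolute value. Taylor's theorem gives $\mathbb E F(\hat p)\ge F(p)-(2k^2/r)\mathrm{OPT}_t$.

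Swap rounding [7] turns an average $\hat p$ of $r$ independent sets into an independent subset $S$ of their union with $\mathbb E f(S)\ge F(\hat p)$. It uses $\mathrm{poly}(k,r)$ independence queries and no value queries.

Since $f(S)\le\mathrm{OPT}_t$, one trial of this whole procedure gives at least its mean minus $\varepsilon\,\mathrm{OPT}_t$ with probability at least $\varepsilon$. Output the best of $O(\varepsilon^{-1}\log n)$ trials, and take a union bound over $t$. ∎

## 3. The lower bound

Apart from $\alpha$, $\rho$ and the model, the notation here is independent of Section 2.

Each part of the matroid will follow a random walk and receive heavier elements whenever the walk sets a record. The optimal elements are hidden among those of the last record. The other elements overlap so that the best use of a part is to spread it evenly over its last $m$ records. That yields exactly $\rho$ in the limit.

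### 3.1 A stopping rule

Fix an integer $g\ge2$, and put
$$\gamma=1+1/g,\qquad\theta=1-1/\gamma,\qquad m=\lceil\alpha g\rceil,\qquad U(r)=\max\{0,\,1-\gamma^{r-m}\}.$$
A *path* is a sequence $W_0=0,W_1,\dots$ with steps $\pm1$ that tends to $-\infty$. Let $R_t=\max_{s\ge t}W_s-W_t$. Call time $t$ *kept* if $R_t<m$.

Fix $t$, and let $s_1<s_2<\cdots$ be the times after $t$ at which $W=W_t-1$. There is at least one such time, and there are finitely many. Put $H(a,b)=\max_{a\le s\le b}W_s-(W_t-1)$. Since $U(0)>0$, the equations
$$\sum_{i\le l}p_i\,U(H(s_i,s_l))=U(H(t,s_l)),\qquad l=1,2,\dots \tag{4}$$
determine numbers $p_1,p_2,\dots$ in turn.

**Lemma 4.** The $p_l$ are nonnegative and sum to at most $1$. If $p_l>0$, then $H(t,s_l)<m$. Moreover,
$$\sum_lp_l\,U(R_{s_l})=U(R_t+1). \tag{5}$$

*Proof.* Suppose $p_1,\dots,p_{l-1}$ are nonnegative with sum at most $1$. For $l>1$, put $y=U(H(s_{l-1},s_l))$. Since $U$ is nonincreasing,
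$$\sum_{i<l}p_iU(H(s_i,s_l))=\sum_{i<l}p_i\min\{U(H(s_i,s_{l-1})),y\}\le\min\{U(H(t,s_{l-1})),y\}.$$
The right side equals $U(H(t,s_l))$. So $p_l\ge0$, which is also clear for $l=1$.

If $H(t,s_l)\ge m$, the right side of (4) is zero, so $p_l=0$. Otherwise it is positive and at most each $U(H(s_i,s_l))$, so $\sum_{i\le l}p_i\le1$.

After the last time $s_l$, the path stays below $W_t-1$. For that $l$, equation (4) is (5). ∎

Let the *successor* of $t$ be $s_l$ with probability $p_l$. With the remaining probability, $t$ has no successor. The number $p_l$ depends only on the steps between $t$ and $s_l$. So the successor is a stopping time, which we implement with one independent uniform random number per time step.

The *chain from $\beta$* is $t_0=\beta,t_1,t_2,\dots$, where each time is the successor of the previous one. Let $K$ be its number of kept times, and let $Y=K\ln\gamma$.

**Lemma 5.** Fix a path whose steps are eventually all $-1$. Whenever $t_j$ exists,
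$$\mathbb E[e^{-Y}\mid t_0,\dots,t_j]\le\gamma^{R_{t_j}-m-j}.$$

*Proof.* On the final descent, a time has a successor with probability $U(1)/U(0)<1$. So the chain is almost surely finite.

Put $V=1-U$. Then $V(r)=V(r+1)/\gamma$ for $r<m$, and $V(r)=V(r+1)=1$ otherwise. Let $K_j$ count the kept times among $t_0,\dots,t_{j-1}$. By (5), the sequence $\gamma^{-K_j}V(R_{t_j})$, continued by $\gamma^{-K}$ after the chain ends, is a bounded martingale. Hence the conditional expectation equals $\gamma^{-K_j}\min\{1,\gamma^{R_{t_j}-m}\}$.

For $1\le i\le j$ we have $W_{t_{j-i}}=W_{t_j}+i$. By Lemma 4, the path stays below $W_{t_{j-i}}+m$ on $[t_{j-i},t_j]$. So $t_{j-i}$ is kept whenever $i>R_{t_j}-m$. Thus $K_j\ge j-\max\{0,R_{t_j}-m\}$, and the bound follows. ∎

**The random walk.** Now take independent steps, each $+1$ with probability $1/(1+\gamma)=g/(2g+1)$. Then $\Pr[R_t\ge r]=\gamma^{-r}$. Let $\delta$ be the probability that a time has no successor. By (5) and the strong Markov property, $(1-\delta)\,\mathbb EU(R_0)=\mathbb EU(R_0+1)$. Direct summation gives
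$$\mathbb EU(R_0)=1-\gamma^{-m}(1+m\theta),\qquad \mathbb EU(R_0)-\mathbb EU(R_0+1)=m\theta\gamma^{-m}/g .$$
So $\delta>0$, and as $g\to\infty$,
$$g\delta=\frac{m\theta}{\gamma^m-1-m\theta}\to\frac{\alpha}{e^\alpha-1-\alpha}=\alpha .$$

By (5), the successor of a time that is not kept is not kept. So the kept times form a prefix of the chain, and $\Pr[K>j]=(1-\delta)^j(1-\gamma^{-m})$. In the limit, $Y$ is $0$ with probability $e^{-\alpha}$ and is otherwise exponential with rate $\alpha$. Therefore
$$A:=\mathbb E[1-(1+Y)e^{-Y}]\to\frac{1-e^{-\alpha}}{(1+\alpha)^2},\qquad A':=\frac{\gamma^{-m}\delta}{1-(1-\delta)/\gamma}\to\frac{\alpha e^{-\alpha}}{1+\alpha}.$$
Using $e^\alpha=\alpha+2$,
$$A+A'\to\rho\quad\text{as }g\to\infty. \tag{6}$$

Call $t\ge1$ a *record* if $W_t>W_s$ for all $s<t$. Let $\pi_t=\mathbb E[\gamma^{W_t}\mathbf 1(t\text{ is a record})]$. Weighting by $\gamma^{W_t}$ swaps the two step probabilities. Reversing time, $\pi_t$ is the probability that a walk with upward drift is positive at times $1,\dots,t$. So $\pi_t$ decreases to some $\pi_\infty>0$. A record at time $t$ raises the running maximum of $\gamma^W$ by $\theta\gamma^{W_t}$, so
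$$\mathbb E\max_{t\le T}\gamma^{W_t}=1+\theta\sum_{t=1}^T\pi_t. \tag{7}$$

### 3.2 The instance

The constants $g,T,L,d$ will be chosen in this order, depending only on $\varepsilon$. The growing parameter is $B$. Put $q=\lceil\ln^3B\rceil$ and $D=2g+1$.

**Labelings.** An *atom* is a pair $(a,c)\in[q]\times\mathbb Z_{DL}$, and $a$ is its *group*. A random *labeling* gives each group an independent uniform shift $\sigma_a\in\mathbb Z_{DL}$. The atom $(a,c)$ is *active* if $c+\sigma_a\in\{0,\dots,D-1\}$, and then its label is that number. Inactive atoms have label $0$.

A *block* consists of an offset in $\mathbb Z_D$ and a $d$-tuple of atoms. Its *sum* is the offset plus the labels, modulo $D$. Its *step* is $+1$ if the sum lies in $\{1,\dots,g\}$, and $-1$ otherwise. A *location* is a sequence $z=(z_1,\dots,z_T)$ of blocks. Let $N=\mathrm{polylog}(B)$ be the number of locations.

**The tree.** Take the complete $B$-ary tree of depth $T$. Give each non-root node an independent labeling. A node at depth $t$ determines $W_1(z),\dots,W_t(z)$: step $s$ is the step of $z_s$ under the labeling of its depth-$s$ ancestor. A leaf determines a whole path, with all steps after time $T$ equal to $-1$. For any labelings, a uniform location gives the first $T$ steps of the random walk of Section 3.1.

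**Elements and updates.** A node $v$ at depth $t\ge1$ holds $M_t=B^{T+1-t}$ elements of *type* $(v,z)$ for each location $z$. A set is independent if it has at most $b=N^5$ elements with each location. The rank is $k=bN$.

Traverse the tree depth-first. Insert a node's elements on entering it, and delete them on leaving it. This makes $n=2TNB^{T+1}$ updates.

**Neighbors.** A random *$t$-neighbor* $u$ of $z$ is drawn as follows.

- For $s\le t$, the block $u_s$ is uniform.
- For $s>t$, the block $u_s$ is $z_s$ with the atom in a uniform position $j_s$ replaced by a uniform atom.

All these choices are independent. Given the positions $j_s$, the transition probability is symmetric in $z$ and $u$. Let $P_t(z,u)$ be the probability of obtaining $u$.

**The base function.** For $v$ at depth $t$, put
$$w_v(z)=\frac{\delta}{\theta\pi_t}\,\gamma^{W_t(z)}\,\mathbf 1(t\text{ is a record for }z).$$
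This depends only on $z_1,\dots,z_t$, and its average over $z$ is $\delta/\theta$.

A random *point* consists of a uniform $\beta\in[T]$, a uniform location $u$, and an independent uniform number at each node. A node at depth $t$ *touches* the point if $t$ is in the chain from $\beta$. The chain is computed from the steps of $u$ and the random numbers along the branch to that node. This is well defined because successors are stopping times.

For a vector $x\ge0$ indexed by types, define
$$X=\sum_{v\text{ touching the point}}\ \sum_zx_{v,z}\,w_v(z)\,P_{\mathrm{depth}(v)}(z,u),\qquad F_0(x)=\mathbb E[1-e^{-X}].$$
The expectation is over the point only.

**Planting.** Fix a leaf, with branch $v_1,\dots,v_T$. A type $(v_t,z)$ is *special* if $t<T$, time $t$ is a record for $z$, and $R_t(z)=0$. Each location has at most one special type.

In the $t$-neighbor experiment, put
$$\Lambda=\prod_{s>t}L\cdot\mathbf 1(\text{the atom of }u_s\text{ in position }j_s\text{ is active under the labeling of }v_s).$$
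Let $P_t^*(z,u)=\mathbb E[\Lambda\,\mathbf 1(\text{the neighbor is }u)]$. Let $\delta_t$ be the probability, for the random walk, that $t$ has no successor at or before time $T$. Then $\delta_t\to\delta$ as $T-t\to\infty$.

For a special type $i=(v_t,z)$ and a point, put
$$\hat c_i=w_{v_t}(z)\,P_t^*(z,u)/\delta_t$$
if $v_t$ is the last node of the branch that touches the point. Otherwise put $\hat c_i=0$. Finally, define
$$c_i=\frac{\hat c_i}{\max\{1,\sum_{i'}\hat c_{i'}\}},\qquad F_i(x)=\mathbb E[c_ie^{-X}].$$

### 3.3 The gap

**Lemma 6.** The constants can be chosen so that the following hold for all labelings and every leaf.

(a) If $x$ is supported on $v_1,\dots,v_T$ and $\sum_tx_{v_t,z}\le1$ for every $z$, then $F_0(x)\le\rho+\varepsilon$.

(b) $\sum_iF_i(0)\ge1-\varepsilon$, where the sum is over special types.

*Proof.* (a) Continue the point's chain beyond time $T$ using extra random numbers, and define $Y$ from it. By concavity,
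$$1-e^{-X}\le1-(1+Y)e^{-Y}+Xe^{-Y}. \tag{8}$$

For the infinite random walk, the chain is finite and the walk eventually stays below all levels the chain consults. Replacing the steps after that time by $-1$ does not change $Y$. Since $\beta$ is uniform in $[T]$, the mean of $1-(1+Y)e^{-Y}$ tends to $A$ as $T\to\infty$.

By Lemma 5, the coefficient of $x_{v_t,z}$ in $\mathbb E[Xe^{-Y}]$ is at most
$$\frac{w_{v_t}(z)}{NT}\sum_uP_t(z,u)\sum_{\beta,j}\Pr[t_j=t\mid\beta,u]\;\gamma^{-j}\,\gamma^{R_t(u)-m}.$$
The probability here depends only on $u_1,\dots,u_t$. Under $P_t(z,\cdot)$, these blocks are uniform and independent of $R_t(u)$. By shift invariance, $\sum_\beta\Pr[t_j=t\mid\beta]\le(1-\delta)^j$.

A replacement changes a block sum only if the old or the new atom is active. Each new atom is active with probability $1/L$. Let $a(z)$ be the sum, over the $T$ blocks of $z$, of the fraction of active atoms. Then $R_t(u)=R_t(z)$ except with probability at most $a(z)+T/L$, and always $R_t(u)\le T$.

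Since $W_t+R_t\le\max_{s\le T}W_s$, the coefficient is at most
$$\frac{A'}{NT\theta\pi_\infty}\Big(\max_{s\le T}\gamma^{W_s(z)}+\gamma^{2T}\big(a(z)+T/L\big)\Big).$$
This bound does not depend on $t$, and $a(z)$ has average $T/L$. Summing over $z$ and using (7),
$$\mathbb E[Xe^{-Y}]\le A'\cdot\frac{1+\theta\sum_{t\le T}\pi_t+2T\gamma^{2T}/L}{T\theta\pi_\infty}.$$
The right side approaches $A'$ when $T$, and then $L$, is large. Now (6) and (8) give (a).

(b) We have $\sum_iF_i(0)=\mathbb E\min\{1,\sum_i\hat c_i\}$. Call $u$ *balanced* if, in each block and for each of the $D$ labels, at least a $(1-T^{-2})/(DL)$ fraction of the atoms are active with that label. A uniform $u$ is balanced with probability tending to $1$ as $d\to\infty$.

Suppose $u$ is balanced and the last touching node is $v_t$ with $t<T$. By symmetry of the neighbor experiment,
$$\sum_i\hat c_i=\frac1{\delta_t}\,\mathbb E\big[w_{v_t}(z)\,\Lambda\,\mathbf 1(R_t(z)=0)\big],$$
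where $z$ is now a random $t$-neighbor of $u$, and $\Lambda$ still tests the atoms of $u$. The factor $w_{v_t}(z)$ is independent of the others and has mean $\delta/\theta$.

Consider a block $s>t$, and condition on its new atom. For each residue modulo $D$, exactly one label of the removed atom gives $z_s$ that sum. So, under the weight $L\cdot\mathbf 1(\text{active})$, each residue has mass at least $(1-T^{-2})/D$. With uniform sums, $R_t=0$ has probability at least $\theta$. Therefore
$$\sum_i\hat c_i\ge(1-T^{-2})^T\,\delta/\delta_t .$$
The chain of the random walk is almost surely finite and $\beta$ is uniform. So $T-t\ge\sqrt T$ with probability tending to $1$ as $T\to\infty$, and for such $t$ we have $\delta/\delta_t\to1$. Taking $T$, and later $d$, large proves (b). ∎

From now on the constants are fixed, and asymptotics refer to $B\to\infty$.

### 3.4 The submodular function

For each type, choose $b$ of its elements uniformly as *candidates*. The candidates of special types are *marked*. They form an independent set $O$.

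For a set $S$, let $x=x(S)$ count its unmarked elements by type, divided by $b$. Let $n_i$ count its marked elements of type $i$.

Put $\xi=q^{-1/4}/N$. Let $\psi(s)$ equal $0$ for $s\le\xi$, equal $(s-\xi)^2/(2\xi)$ on $[\xi,2\xi]$, and equal $s-3\xi/2$ for $s\ge2\xi$. Then $\psi(s)\ge s-2\xi$, and $\psi'$ takes values in $[0,1]$ and is $(1/\xi)$-Lipschitz. Define
$$G_i(x)=b\big[F_0(x+\mathbf 1_i/b)-F_0(x)\big],\qquad\hat G_i=G_i+\psi(F_i-G_i),$$
$$\varphi(S)=F_0(x)+\frac1b\sum_{i:n_i\ge1}\Big[\hat G_i(x)+(n_i-1)\big(F_i(x)-2\xi\big)\Big],$$
$$f(S)=\min\big\{1,\ \varphi(S)+\varepsilon\ln(1+|S|/k)\big\}.$$
The *null function* $f^0$ is defined in the same way with no marked elements. Since $\varphi\ge-2\xi N=-o(1)$, both functions equal $1$ on all sets of size at least $k_{\max}=\lceil ke^{2/\varepsilon}\rceil$.

**Lemma 7.** For large $B$, both $f$ and $f^0$ are monotone and submodular, and $f(O)\ge1-\varepsilon-o(1)$.

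*Proof.* It suffices to check the first and second differences of $\varphi(S)+\varepsilon\ln(1+|S|/k)$ for $|S|\le k_{\max}$, since truncation at $1$ preserves their signs. In this range the logarithmic term has first differences $\Omega(1/k)$ and second differences $-\Omega(1/k^2)$.

*Marked elements.* The marginal in $\varphi$ of a marked element of type $i$ is $\hat G_i(x)/b$ if $n_i=0$, and $(F_i(x)-2\xi)/b$ otherwise. The second expression is at most the first. Both are nonincreasing in $x$, because $F_i$ and $G_i$ are, and $\hat G_i$ is nondecreasing in each of $F_i$ and $G_i$. So all second differences involving a marked element are nonpositive. Both marginals are at least $-2\xi/b=-o(1/k)$.

*Unmarked elements.* Fix the numbers $n_i$. Up to an additive constant,
$$\varphi=\mathbb E\Big[1-\Big(1-\sum_i\frac{n_i}{b}c_i\Big)e^{-X}\Big]+\frac1b\sum_{i:n_i\ge1}(\hat G_i-F_i).$$
We have $n_i\le b$ and $\sum_ic_i\le1$. So the first term is nondecreasing in $x$ and has nonpositive second partial derivatives.

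The coefficients of $X$ are $O(1)$. Hence each $\hat G_i-F_i$ has first partial derivatives that are $O(1)$ and are $O(1/\xi)$-Lipschitz in each coordinate. There are at most $N$ special types. So the second term has first differences $O(N/b^2)=o(1/k)$ and second differences $O(N/(\xi b^3))=o(1/k^2)$. The logarithmic term absorbs these errors.

The same argument applies to $f^0$. Finally, $\varphi(O)\ge\sum_i(F_i(0)-2\xi)$, and Lemma 6(b) applies. ∎

If $S$ has no marked element, then $f(S)=f^0(S)$. The same holds if $S$ has exactly one marked element, of type $i$, and
$$F_i(x)\le G_i(x)+\xi\quad\text{at }x=x(S). \tag{9}$$

**Lemma 8.** Fix the leaf, a type $i=(v_t,z)$ with $t<T$, and the labelings outside the subtree of $v_{t+1}$. Fix a vector $x$ that vanishes on that subtree. Over the remaining labelings, the probability that $i$ is special and $F_i(x)>G_i(x)+\xi$ is $B^{-\omega(1)}$.

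*Proof.* Let $h(u)=\mathbb E[\mathbf 1(v_t\text{ touches the point})\,e^{-X}\mid u]\in[0,1]$. It depends only on the fixed labelings. Let $\ell(u)$ be the probability, given $u$, that $t$ has no successor at or before time $T$ along the planted branch. That event uses only the random numbers at $v_{t+1},\dots,v_T$, on which $X$ does not depend. Hence, for a random $t$-neighbor $u$ of $z$,
$$G_i(x)=\frac{w_{v_t}(z)}N\,\mathbb E_u[h(u)]\pm O(1/b),\qquad F_i(x)\le\frac{w_{v_t}(z)}N\,\Xi,$$
where $\Xi=\mathbb E_u[\Lambda\,\ell(u)\,h(u)]/\delta_t$.

In the labelings of $v_{t+1},\dots,v_T$, condition on the shifts of all groups that occur in $z$. With probability $1-O(1/q)$ over $u$, no new atom in a block $s>t$ lies in one of these groups. Fix such a $u$. Over the remaining shifts, each new atom is independently active with probability $1/L$, and it then makes its block sum uniform. So $\Lambda\,\ell(u)$ has mean $\delta_t$. Thus $\Xi$ has mean $\mathbb E_u[h(u)]\pm O(1/q)$.

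At most $Tq$ independent shifts remain, and each changes $\Xi$ by $O(1/q)$. By McDiarmid's bounded-differences inequality, $\Xi$ exceeds its mean by $\Omega(q^{-1/4})$ with probability $e^{-\Omega(\sqrt q)}=B^{-\omega(1)}$. Since $w_{v_t}(z)=O(1)$ and $1/b=o(\xi)$, the lemma follows. ∎

### 3.5 Proof of Theorem 2

Take $c=1/(2T+3)$, so that $n^c\le\sqrt B$ for large $B$. Run the algorithm on $f^0$ with random labelings. Count its output after the insertions of each leaf as one more query. The expected number of queries is $O(NB^{T+3/2})$.

Independently of this run, choose a uniform leaf and the candidates. Consider the queries $S$ of size below $k_{\max}$, up to and including the output at the planted leaf. Call $S$ *bad* if one of the following holds for some $t<T$.

1. $S$ contains a candidate of $v_t$ and is asked while the traversal is in the subtree of $v_{t+1}$.
2. $S$ contains two candidates of $v_t$.
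3. $S$ is asked before $v_{t+1}$ is entered, and contains an element $e$ of a special type $i=(v_t,z)$ with $F_i(x)>G_i(x)+\xi$. Here $x$ counts all elements of $S\setminus\{e\}$ by type, divided by $b$.

In case 1, the node $v_{t+1}$ must be the depth-$(t+1)$ node of the current branch. For a given query and element, the probability is at most $B^{-(t+1)}\,b/M_t=b/B^{T+2}$.

In case 2, for a given pair of elements, the probability is at most $B^{-t}(b/M_t)^2\le b^2/B^{T+2}$.

So cases 1 and 2 have total probability $O(Nk_{\max}^2b^2/\sqrt B)=o(1)$.

The queries in case 3 contain no element from the subtree of $v_{t+1}$. They are determined by the algorithm's coins and the labelings outside that subtree. Lemma 8 and a union bound give probability $o(1)$.

Suppose no query is bad. A query with marked elements from two depths would fall under case 1. So each query under consideration has at most one marked element, and (9) holds if it has one. Larger queries have value $1$ under both functions. Therefore the runs on $f$ and $f^0$ coincide through the output at the planted leaf.

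By case 1, that output has no marked element. It is independent and live, so by Lemma 6(a) its value is at most $\rho+2\varepsilon$. Since $f\le1$, the expected value of this output on $f$ is at most $\rho+2\varepsilon+o(1)$.

The same bound holds for some fixed choice of labelings, leaf and candidates. At that time $O$ is live, and $f(O)\ge1-\varepsilon-o(1)$. Rescaling $\varepsilon$ proves the theorem. ∎

### 3.6 Proof of Theorem 3

Fix a leaf and stream only the elements of $v_1,\dots,v_T$, in this order. The stream has length $\Theta(NB^T)$. With the same $c$, the algorithm stores at most $s=\sqrt B$ elements.

Run it on $f^0$, and choose the candidates independently. For each $t<T$:

- A candidate of $v_t$ is in memory when $v_{t+1}$ begins with probability at most $sb/M_t=o(1)$.
- At most $NM_ts$ pairs of elements of $v_t$ are ever stored together. So two of its candidates are stored together with probability at most $Nsb^2/M_t=o(1)$.
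- Case 3 above has probability $o(1)$ by Lemma 8, since there are polynomially many queries.

Outside these events, the runs on $f$ and $f^0$ coincide and the output has no marked element. Lemmas 6(a) and 7 finish the proof as before. ∎
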